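\documentclass[10pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Gh}{\mathcal{G}}
\newcommand{\Xf}{\mathfrak{X}}
\newcommand{\qf}{\mathfrak{q}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sha}{\operatorname{Sha}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\Av}{\operatorname*{Av}}
\newcommand{\Norm}{\operatorname{N}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{cor}[lemma]{Corollary}
\newcommand{\rem}{\medskip\noindent{\bf Remark:\ }}
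\newcommand{\example}{\medskip\noindent{\bf Example:\ }}

\begin{document}

\begin{center}
{\bf\Large Refined Bloch-Kato Formula and Main Conjecture\\
for Dirichlet Characters and Artin Motives}\\[2ex]
Claude. Autonomous unpublished manuscript
\end{center}

\section*{Introduction}

The Tamagawa number conjecture of Bloch and Kato \cite{BK} relates a special
value of an $L$-function to the order of a Shafarevich-Tate group. The Main
Conjecture of Iwasawa theory relates a $p$-adic $L$-function to the
characteristic ideal of an Iwasawa module. Huber and Kings \cite{HK}
established both for all Dirichlet characters and all odd primes $p$.

Orders and characteristic ideals are determinants, and a determinant forgets
most of a module. This paper recovers the modules themselves from the
$L$-values.

\medskip
\noindent{\bf Theorem \ref{reclaw}, \ref{refinedmc}, \ref{refinedbk}:}
{\it Let $p\neq 2$ and let $F$ be an abelian number field, or more generally
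any totally real or CM field. The first derivatives of the $p$-adic
$L$-function in tame directions obey a reciprocity law. Through it they
determine, as Galois modules, the Iwasawa module of $F(\mu_{p^\infty})$ and
the Shafarevich-Tate groups $\Sha(F,r)$ of $\Z_p(r)$ for all $r\in\Z$. For
$r\geq 2$ the orders of all multiples $t\Sha(F,r)^{\pm}$, with $t$ in the
group ring, are given by averages of these derivatives.}
\medskip

Here is the simplest case. Let $r\geq 2$ be even, let $B_r(x)$ be the
Bernoulli polynomial, and put $\psi(x)=e^{2\pi ix}$ for $x\in\Q_p/\Z_p$. The
Bloch-Kato conjecture gives the order of $K_{2r-2}(\Z)\otimes\Z_p$ in terms of
$B_r$. We show that for all $j\geq 0$ and all large $m$
\[
\frac{1}{\#\,p^j\big(K_{2r-2}(\Z)\otimes\Z_p\big)}
=\Av_{q,\,\log}\ \psi\Big(\frac{p^j}{B_r}\sum_{a=1}^{q-1}B_r(a/q)\log(a)\Big).
\]
The average runs over the primes $q\equiv 1\bmod p^m$ and the surjections
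$\log:(\Z/q)^\times\to\Z/p^m$. Varying $j$ gives all elementary divisors.

On the level of determinants, the theorem of \cite{HK} was completed by Burns
and Greither \cite{BG}, Flach \cite{Fl}, and Burns and Flach \cite{BF}, who
treat group ring coefficients and the prime $2$. Finer information has come
from Kolyvagin's derivatives of high order. Mazur and Rubin \cite{MR} obtain
the structure of Selmer groups over discrete valuation rings. Kurihara
\cite{Ku} computes the higher Fitting ideals of the Iwasawa module of an odd
character of order prime to $p$ without trivial zero; see also Ohshita
\cite{Oh} for even characters and Angurel \cite{An}. Burns, Kurihara and Sano
\cite{BKS} obtain equivariant higher Fitting ideals at $s=0$. These results
concern Fitting ideals, which in general do not determine a module over a group
ring or an Iwasawa algebra. A description of the minus part by modular symbols
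is the subject of Sharifi's conjecture \cite{Sh}.

The theorem above determines the module up to isomorphism. It covers both
parities, and it needs no hypothesis on the characters, on $[F:\Q]$, on trivial
zeroes, on $\mu$-invariants or on Leopoldt's conjecture. It uses only first
derivatives. The point is to study the derivative at an auxiliary prime $q$ as
a function of $q$. Modulo the $L$-function itself, this function depends in the
limit only on the Frobenius of $q$, and it is a quadratic form on a Galois
group. The field cut out by this form contains the relevant class field, and
the Gauss sums of the form are the reciprocals of the orders we want.

Several ideas are borrowed. The relation between tame derivatives and
regulators goes back to Gross \cite{Gr}, and its derivation from determinants
by Bockstein maps is due to Burns \cite{Bu}. Wake \cite{Wa} studies tame
derivatives of Riemann zeta values in higher weight. McCallum \cite{Mc}
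computes Cassels pairings by Kolyvagin classes. The pairing of section
\ref{secpairing} is a form of Iwasawa's adjoint pairing \cite{Iw}. The notion
of a field governing a function on primes is that of Cohn and Lagarias
\cite{CL}. The proof rests on:
\begin{enumerate}
\item global duality and the Chebotarev density theorem;
\item Tate's lemma on the cohomology of $\Q_p/\Z_p(r)$ in the cyclotomic tower;
\item the equivariant Main Conjecture, due to Burns and Greither \cite{BG} over
$\Q$ and to Johnston and Nickel \cite{JN} over totally real fields.
\end{enumerate}
Thus the known determinant formula is an input which we refine. We do not prove
new cases of the rationality part of the Bloch-Kato conjecture, and we do not
treat $p=2$.

\medskip
\noindent{\bf Overview:} Section 1 defines the tame derivatives and states the
results. Section 2 puts the Main Conjecture in matrix form and constructs a
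pairing. Section 3 proves the reciprocity law. The refinements of the Main
Conjecture and of the Bloch-Kato formula are deduced in sections 4 and 5.

\section{Shafarevich-Tate groups and tame derivatives}

\subsection{Iwasawa modules and Shafarevich-Tate groups}

Let $p$ be an odd prime, $k$ a totally real number field and $F/k$ a finite
abelian extension with group $G$. We assume that $F$ is totally real or CM.
Dirichlet characters correspond to $k=\Q$. An arbitrary totally real or CM
field $F$ is covered by taking for $k$ its maximal totally real subfield.

Put $F_j=F(\mu_{p^j})$, $K=\bigcup_jF_j$ and $\Gh=\Gal(K/k)$. Let $\kappa$ be
the cyclotomic character and $c\in\Gh$ complex conjugation. The eigenspaces of
$c$ are denoted by $\pm$, and Pontryagin duals by $\vee$. We fix a generator
$\zeta$ of $\Z_p(1)$ and use it to identify Tate twists as abelian groups.

Let $S$ be a finite set of finite primes of $k$ containing those above $p$ and
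those ramified in $F$. Write $\Oh_S$ for the ring of $S$-integers of $k$, and
$k_S$ for the maximal extension unramified outside $S$ and infinity. Let $\Xf$
be the Galois group of the maximal abelian pro-$p$ extension of $K$ in $k_S$.
Let $L/K$ be the maximal subextension in which all primes above $S$ split
completely. The {\em Iwasawa module} is
\[
X=\Gal(L/K)=\varprojlim_j\Pic(\Oh_{F_j,S})\otimes\Z_p .
\]
It does not depend on $S$, because the residue fields of $K$ away from $p$ have
no $p$-extensions.

\begin{defn}
For $r\in\Z$ the {\em Shafarevich-Tate group} is the $\Z_p[G]$-module
\[
\Sha(F,r)=\ker\Big(H^2(\Oh_F[1/p],\Z_p(r))\to
\bigoplus_{v\mid p}H^2(F_v,\Z_p(r))\Big).
\]
\end{defn}

For $r=1$ it is $\Pic(\Oh_F[1/p])\otimes\Z_p$. For $r\geq 2$ it is finite by
Soul\'e \cite{So}.

\subsection{The $p$-adic $L$-function and its tame derivatives}

Let $\Lambda=\Z_p[[\Gh]]^-$. For $r\geq 2$ put $\eta=(-1)^r$, $R=\Z_p[G]^\eta$
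and $R_\Q=R\otimes\Q_p$, and define
\[
\pi_r:\Lambda\to R,\qquad g\mapsto\kappa(g)^{1-r}g|_F .
\]
The maps $\pi_2$ for the fields $F_j$ identify $\Lambda$ with
$\varprojlim_j\Z_p[\Gal(F_j/k)]^+$.

Fix a prime $l\notin S$ of $k$. Frobenius elements are arithmetic and are
denoted by $\phi$. By Deligne and Ribet \cite{DR} there is a unique
$\theta\in\Lambda$, the {\em $p$-adic $L$-function}, such that
\[
\theta_r:=\pi_r(\theta)=(1-\Norm l^{\,r}\phi_l^{-1})
\sum_{g\in G}\zeta_S(1-r,g)\,g^{-1}
\]
for all $r\geq2$, and likewise for all $F_j$. Here $\zeta_S(s,g)$ is the
partial zeta function. The functional equation shows that $\theta_r$ is
invertible in $R_\Q$. In particular $\theta$ is not a zero divisor. Adding a
prime $q$ to $S$ multiplies $\theta$ by $E_q=1-\phi_q^{-1}$.

Let $\qf$ be a prime of $\bar\Q$ above a prime $q$ of $k$ with
$\Norm q\equiv1\bmod p^m$. The tame character and $\zeta$ give a surjection of
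the inertia group of $\qf$ onto $\Z/p^m$. Let $S'\supset S$ be a finite set
containing neither $l$ nor $q$. A {\em logarithm at $\qf$} is a homomorphism
\[
\nu:\Gal(k_{S'\cup\{q\}}/k)\to\Z/p^m
\]
which extends this surjection. We call $S'$ {\em $m$-admissible} if logarithms
exist at all such $\qf$. Admissible sets exist for every $m$, see
\ref{admissible}.

\example For $k=\Q$ the set $S$ is $m$-admissible for all $m$. One can take for
$\nu$ the discrete logarithm $\log_\qf$ on $\Gal(\Q(\mu_q)/\Q)=(\Z/q)^\times$,
defined by $a^{(q-1)/p^m}\equiv\zeta_{p^m}^{\log_\qf a}\bmod\qf$.
\medskip

Put $B=\Lambda[\epsilon]/(\epsilon^2,p^m\epsilon)$ and
$E'=\prod_{v\in S'\smallsetminus S}E_v$. Let $k_\nu$ be the field cut out by
$\nu$. It is totally real because $p$ is odd.

\begin{defn}\label{derivative}
Take the $p$-adic $L$-function of $Kk_\nu/k$ for the set $S'\cup\{q\}$ and map
it to $B$ by $g\mapsto g|_K\,(1+\nu(g)\epsilon)$. The image has the form
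\[
E_qE'\theta+\epsilon D_\qf .
\]
We call $D_\qf\in\Lambda/p^m$ the {\em tame derivative} at $\qf$.
\end{defn}

So $D_\qf$ is an explicit linear combination of partial zeta values, weighted
by $\nu$. We say that a sequence of primes $\qf_i$, not above $S'\cup\{l\}$,
{\em tends to} $\sigma\in G_K$ if $\phi_{\qf_i}\to\sigma$ in $\Gal(k_{S'}/k)$.
By Chebotarev's theorem every $\sigma$ is such a limit. In this situation
$\Norm q_i\to1$ in $\Z_p$, so that for admissible $S'$ the derivative
$D_{\qf_i}$ is defined for large $i$.

\subsection{Main Theorem}

\begin{thm}[Reciprocity law]\label{reclaw}
There is a unique continuous function
\[
\delta:G_K\to\Lambda/\theta
\]
with the following property. If $S'$ is $m$-admissible and $\qf_i$ tends to
$\sigma$, then for every choice of logarithms
\[
\lim_{i\to\infty}D_{\qf_i}=E'\,\delta(\sigma)\quad\text{in }
\Lambda/(p^m,E'\theta).
\]
\end{thm}

Thus $\delta$ is defined by $L$-values. For $k=\Q$ it is just the limit of the
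$D_\qf$ modulo $\theta$. The {\em governing field} $\Omega$ of $\delta$ is the
fixed field of its group of periods
\[
\{\tau\in G_K\mid\delta(\sigma\tau)=\delta(\sigma)\text{ for all }
\sigma\in G_K\}.
\]

\begin{thm}[Refined Main Conjecture]\label{refinedmc}\
\begin{description}
\item[a)] The field $\Omega$ is an abelian pro-$p$ extension of $K$, Galois
over $k$ and contained in $k_S$. Sending $\tau$ to the function
$\sigma\mapsto\delta(\sigma\tau)-\delta(\sigma)-\delta(\tau)$ embeds
$\Gal(\Omega/K)$ into $\Hom(G_K,\Lambda/\theta)$.
\item[b)] We have $L\subset\Omega$ and
\[
\Gal(\Omega/K)^-=X^- .
\]
The whole module $X$ is the quotient of $\Gal(\Omega/K)$ by the decomposition
groups of the primes above $S$.
\item[c)] For $r\neq1$ we have $\Sha(F,r)\cong X(r-1)_{\Gal(K/F)}$. For every
$r\in\Z$ and every $\Z_p[G]$-lattice $T$,
\[
H^2(\Oh_S,T(r))^\vee\cong
H^1\big(\Gal(\Omega/k),(\Delta_v)_{v\in S};T^\vee(1-r)\big),
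\]
where the right hand side is group cohomology relative to the decomposition
groups $\Delta_v\subset\Gal(\Omega/k)$.
\end{description}
\end{thm}

For the numerical statement let $r\geq2$ and consider the logarithmic
derivative
\[
\lambda_r(\sigma)=\pi_r(\delta(\sigma))/\theta_r\ \in\ R_\Q/R\subset
\Q_p[G]/\Z_p[G].
\]
Let $\psi(\sum x_gg)=e^{2\pi ix_1}$ for $x_g\in\Q_p/\Z_p$, and let
$t\mapsto t^\#$ be the involution of $\Z_p[G]$ which inverts group elements.
Let $G_K^{(r)}\subset G_K$ be the common kernel of the restrictions to $G_K$ of
the classes in $H^1(\Oh_{F,S},\Z_p(1-r))^\eta$. All Haar measures have total
mass $1$.

\begin{thm}[Refined Bloch-Kato formula]\label{refinedbk}
Let $r\geq2$, $\eta=(-1)^r$ and $t\in\Z_p[G]$. Then
\begin{align}
\frac{1}{\#\,t\Sha(F,r)^\eta}&=\int_{G_K}\psi\big(t\,\lambda_r(\sigma)\big)\,
d\sigma,\label{bk1}\\
\frac{1}{\#\,t\Sha(F,1-r)^\eta}&=\int_{G_K^{(r)}}
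\psi\big(t^\#\lambda_r(\sigma)\big)\,d\sigma.\label{bk2}
\end{align}
These formulas cover every finite module $\Sha(F,n)^\pm$ with $n\neq1$. Indeed,
suppose that it is killed by $p^N$. If the sign is $(-1)^n$, it is isomorphic
to the module in (\ref{bk1}) for every $r\equiv n\bmod(p-1)p^N$. Otherwise it
is isomorphic to the module in (\ref{bk2}) for every
$r\equiv1-n\bmod(p-1)p^N$.
\end{thm}

For Dirichlet characters, formula (\ref{bk1}) is a statement about Bernoulli
polynomials. Let $k=\Q$, let $f$ be a common multiple of $p$ and of the
conductor of $F$, and let $\sigma_a\in G$ be the image of
$a\in(\Z/f)^\times$. For a prime $q\nmid f$ and a surjection
$\log:(\Z/q)^\times\to\Z/p^m$ put
\[
b=\sum_{\substack{0<a<f\\(a,f)=1}}B_r\Big(\frac af\Big)\sigma_a^{-1},\qquad
b_{q,\log}=\sum_{\substack{0<a<fq\\(a,fq)=1}}B_r\Big(\frac a{fq}\Big)
\log(a)\,\sigma_a^{-1}
\]
in $R_\Q$, where the values of $\log$ are lifted to $\Z$ in any way.

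\begin{cor}\label{dirichlet}
Let $F$ be an abelian number field and $r\geq 2$. For all large $m$ and all
$t\in\Z_p[G]$,
\[
\frac{1}{\#\,t\Sha(F,r)^\eta}=\Av_{q,\,\log}\ \psi\big(t\,b_{q,\log}/b\big).
\]
Here one averages first over $\log$ and then, in the sense of natural density,
over the primes $q$ which split completely in $F(\mu_{p^m})$.
\end{cor}

\begin{enumerate}
\item The Bloch-Kato conjecture and the Main Conjecture give the orders of the
Shafarevich-Tate groups and the characteristic ideal of $X$. Theorem
\ref{refinedmc} gives the modules, not only up to pseudo-isomorphism. Part c)
applies to every lattice in every Dirichlet motive, whatever the order of the
character. The choice $T=\Z_p[G]$ gives $K_{2r-2}(\Oh_{F,S})\otimes\Z_p$ for
$r\geq2$. The group $\Sha(F,1)$ is the Galois group of the maximal abelian
$p$-subextension of $\Omega/F$ which is unramified and split above $p$.
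\item The choice $t=p^j$ in \ref{refinedbk} gives the structure as an abelian
group. Multiplying $t$ by the idempotent of a character of order prime to $p$
gives the structure of the corresponding component.
\item For $k=\Q$ the group $G_K^{(r)}$ is the common kernel of Soul\'e's
cyclotomic elements of weight $1-r$. Indeed these span
$H^1(\Oh_{F,S},\Q_p(1-r))^\eta$ by \cite{HK}, sections 3.2 and 3.3. The two
formulas in \ref{refinedbk} correspond to the two parity cases of \cite{HK}.
\item For non-abelian $F$ the theorems include the non-critical Tate twists.
There the Bloch-Kato conjecture for the Artin motives in $h^0(F)$ contains
Gross's rationality conjecture, which we neither use nor prove.
\item The proof separates the two variables of a pairing by the decomposition
$\Xf=\Xf^-\oplus\Xf^+$. This is the main reason for excluding $p=2$.
\end{enumerate}

\section{First steps in the proof}

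\subsection{The Main Conjecture in matrix form}

Let $\T$ be the module $\Lambda$ on which $g\in G_k$ acts by
$\kappa(g)\,g|_K^{-1}$. Complex conjugation acts trivially on it. By Shapiro's
lemma
\[
H^i(\Oh_S,\T)=\varprojlim_jH^i(\Oh_{F_j,S},\Z_p(1))^- .
\]
For $T_r=\T\otimes_{\Lambda,\pi_r}R$ we get
$H^i(\Oh_S,T_r)=H^i(\Oh_{F,S},\Z_p(r))^\eta$. Define the perfect complex
\[
C=\operatorname{Cone}\big(R\Gamma(\Oh_S,\T)\to R\Gamma(\F_l,\T)\big)[-1],
\]
where $\F_l$ is the residue field of $l$. Its formation commutes with derived
change of coefficients.

\begin{thm}[Burns-Greither, Johnston-Nickel]\label{eimc}
The complex $C$ is represented by $[\Lambda^n\xrightarrow{A}\Lambda^n]$ in
degrees $1$ and $2$, with $\det A=\theta$.
\end{thm}

\begin{proof}
The abelian equivariant Main Conjecture says that $R\Gamma(\Oh_S,\T)$ has
torsion cohomology and that its inverse determinant is generated by
$\theta/(1-\Norm l\,\phi_l^{-1})$. For $k=\Q$ this is contained in \cite{BG},
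Theorem 6.1. In general it is the main theorem of \cite{JN}, which rests on
\cite{DK}; under $\mu=0$ it is due to Ritter and Weiss \cite{RW}. The statement
in \cite{JN} is for the $\Lambda$-dual complex, transported to $\Z_p[[\Gh]]^+$
by $g\mapsto\kappa(g)g^{-1}$.

The complex $R\Gamma(\F_l,\T)$ is given by multiplication with
$1-\Norm l\,\phi_l^{-1}$ in degrees $0$ and $1$. Hence the inverse determinant
of $C$ is generated by $\theta$. For finite coefficients, restriction to $\F_l$
is injective on $H^0$, and the cohomological dimensions of $\Oh_S$ and $\F_l$
are at most $2$ and $1$. So $C$ is represented by projective modules in degrees
$1$ and $2$, of equal rank. As $\Lambda$ is a finite product of local rings, we
may take them free and rescale a basis vector.
\end{proof}

We note three consequences. First, $H^2(\Oh_S,\T)$ is a quotient of $H^2(C)$,
so it is killed by $\theta$. Second, $H^1(\Oh_S,\T)$ embeds into
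$H^1(\F_l,\T)$, so it is a torsion module. Third, for $r\geq2$
\begin{equation}\label{acyclic}
H^i(\Oh_{F,S},\Q_p(r))^\eta=0\quad\text{for all }i.
\end{equation}

\subsection{Descent}

Let $\Sha^1(F,n)\subset H^1(\Oh_{F,S},\Q_p/\Z_p(n))$ be the group of classes
which are trivial at all primes above $S$. The next lemma is well known, see
Schneider \cite{Sch}.

\begin{lemma}\label{descent}
a) For $n\neq0$, restriction is an isomorphism
\[
H^1(\Oh_{F,S},\Q_p/\Z_p(n))\cong\Hom(\Xf,\Q_p/\Z_p(n))^{\Gal(K/F)} .
\]
The subgroup $\Sha^1(F,n)$ corresponds to the homomorphisms which factor
through $X$.

b) For $r\neq1$, corestriction induces $X(r-1)_{\Gal(K/F)}\cong\Sha(F,r)$. The
group $\Sha(F,r)$ is unchanged if it is defined with $S$ in place of the primes
above $p$.
\end{lemma}

\begin{proof}
An open subgroup of $\Z_p^\times$ has no higher cohomology on $\Q_p/\Z_p(n)$
for $n\neq0$ (Tate's lemma). Applying this to $\Gal(K/F)$ and to its
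decomposition groups gives a). By Poitou-Tate duality, the group $\Sha(F,r)$
defined with $S$ is dual to $\Sha^1(F,1-r)$. So b) is the dual of a) for
$n=1-r$. The same argument applies to the set of primes above $p$, and $X$ does
not depend on the set.
\end{proof}

Class field theory and Kummer theory give a homomorphism
\[
a:\Xf\twoheadrightarrow X^-\hookrightarrow H^2(\Oh_S,\T).
\]
Let $a_r$ be its composition with $H^2(\Oh_S,\T)\to H^2(\Oh_S,T_r)$. By the
lemma,
\[
a_r:\Xf^-\twoheadrightarrow\Sha(F,r)^\eta
\]
is surjective. The Poitou-Tate pairing of $a_r(\sigma)$ with
$h\in\Sha^1(F,1-r)^\eta$ is $\pm h(\sigma)$. Here and below, a sign $\pm$ in
front of an expression depends only on conventions.

\subsection{A pairing}\label{secpairing}

Let $\partial$ be the connecting map of
$0\to\T\xrightarrow{\theta}\T\to\T/\theta\to0$. Every $x\in H^2(\Oh_S,\T)$ is
killed by $\theta$, hence of the form $\partial y$ with
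$y\in H^1(\Oh_S,\T/\theta)$. The class $y$ restricts to a homomorphism on
$G_K$.

\begin{defn}
For $\sigma\in G_K$ put $\langle x,\sigma\rangle=y(\sigma)\in\Lambda/\theta$.
\end{defn}

This does not depend on $y$. Indeed $y$ is unique up to a class from the
torsion module $H^1(\Oh_S,\T)$, and such a class restricts to zero in the
torsion-free module $\Hom(G_K,\T)$. The pairing is $\Lambda$-linear in $x$. In
$\sigma$ it is a $\Gh$-equivariant homomorphism $\Xf\to\T/\theta$, and
therefore it vanishes on $\Xf^-$.

At finite level, (\ref{acyclic}) shows that the connecting map
\[
H^1(\Oh_S,T_r\otimes\Q_p/\Z_p)\to H^2(\Oh_S,T_r)
\]
is an isomorphism. We denote its inverse by $x\mapsto h_x$.

\begin{lemma}\label{pairing}
a) If $x_r\in H^2(\Oh_S,T_r)$ is the image of $x\in H^2(\Oh_S,\T)$, then
\[
h_{x_r}(\sigma)=\pi_r\langle x,\sigma\rangle/\theta_r\in R_\Q/R .
\]
b) If $h_x$ vanishes on $\Xf^+$ for some $x\in H^2(\Oh_S,T_r)$, then $x=0$.\\
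c) If $\langle x,\Xf^+\rangle=0$ for some $x\in H^2(\Oh_S,\T)$, then $x=0$.\\
d) If $\langle X^-,\tau\rangle=0$ for some $\tau\in\Xf^+$, then $\tau$ maps to
zero in $X^+$.
\end{lemma}

\begin{proof}
a) Map the sequence which defines $\partial$ to
$0\to T_r\to T_r\otimes\Q_p\to T_r\otimes\Q_p/\Z_p\to0$, using $\pi_r$ on the
left and $\pi_r/\theta_r$ in the middle.

b) The class $h_x$ also vanishes on $\Xf^-$. Hence it is zero by Shapiro's
lemma and \ref{descent} a).

c) By a) and b) for the fields $F_j$, the image of $x$ in each
$H^2(\Oh_{F_j,S},\Z_p(2))^+$ is zero. The inverse limit of these groups is
$H^2(\Oh_S,\T)$.

d) Suppose not. Then there is a continuous $h:X^+\to\Q_p/\Z_p(2)$ with
$h(\tau)\neq0$. It is fixed by $\Gal(K/F_j)$ for large $j$, so by
\ref{descent} a) it lies in $\Sha^1(F_j,2)^+$. Its image under the connecting
map is locally trivial, and hence of the form $a_2(\sigma)$ for the field
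$F_j$. By a) we get $\langle a(\sigma),\tau\rangle\neq0$, a contradiction.
\end{proof}

\section{The reciprocity law}

We prove theorem \ref{reclaw} in the more precise form
\begin{equation}\label{formula}
\delta(\sigma)=\pm\langle a(\sigma),\sigma\rangle .
\end{equation}

\subsection{Admissible sets}

\begin{lemma}\label{admissible}
For every $m$ there is an $m$-admissible set $S'$. For every $S'$,
multiplication by $E'$ is an injection
$\Lambda/(p^m,\theta)\to\Lambda/(p^m,E'\theta)$.
\end{lemma}

\begin{proof}
In the localization sequence
\[
H^1(\Oh_{S'\cup\{q\}},\Z/p^m)\to H^0(\F_q,\Z/p^m(-1))\to H^2(\Oh_{S'},\Z/p^m)
\]
the first map is restriction to inertia. So $S'$ is admissible if the second
map is zero for all $q\notin S'\cup\{l\}$. Consider the images of these maps in
the finite group $H^2(\Oh_S,\Z/p^m)$, for all $q\notin S\cup\{l\}$. Their sum
is already the sum over finitely many $q$. Let $S'$ be obtained by adding these
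primes to $S$. Then the whole sum restricts to zero on $\Oh_{S'}$, and $S'$ is
admissible.

Let $\Gamma\cong\Z_p$ be an open subgroup of $\Gh$. Since $\phi_v$ has infinite
order, $E_v$ divides $1-\gamma$ for some $\gamma\neq1$ in $\Gamma$. This
element is not a zero divisor in $\Z/p^m[[\Gamma]]$, and $\Lambda/p^m$ is free
over that ring. So $E'$ is not a zero divisor in $\Lambda/p^m$, which gives the
second assertion.
\end{proof}

\subsection{The derivative at one prime}

In this section $m$ is fixed and $S'=S$. For $j\geq m$ let $I_j$ be the kernel
of $\Lambda\to\Z/p^m[\Gal(F_j/k)]^-$. Then $G_{F_j}$ acts trivially on
$\T/I_j$, and
\[
\big(\Pic(\Oh_{F_j,S})/p^m\big)^-\subset H^2(\Oh_{F_j,S},\mu_{p^m})^-
=H^2(\Oh_S,\T)/I_j .
\]
Let $[\qf]$ be the minus part of the class of the prime of $F_j$ below $\qf$.

\begin{prop}\label{oneprime}
Suppose that $q\notin S\cup\{l\}$ splits completely in $F_j$ and that $\nu$ is
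a logarithm at $\qf$. Then there is $y\in H^1(\Oh_S,\T/\theta)$ such that
\[
\partial y\equiv[\qf]\bmod I_j,\qquad
D_\qf\equiv\pm y(\phi_\qf)\bmod(I_j,\theta).
\]
\end{prop}

\begin{proof}
Note that $E_q\in I_j$. Let $\T_B$ be $\T\otimes_\Lambda B$ with the Galois
action twisted by $1-\nu\epsilon$. Define $C_B$ in the same way as $C$, with
$\T_B$ and $S\cup\{q\}$ in place of $\T$ and $S$. It is a base change of the
complex for $Kk_\nu/k$. By \ref{eimc} for that extension and definition
\ref{derivative}, it is represented by a square matrix with determinant
$E_q\theta+\epsilon D_\qf$. We compute this determinant in a second way.

\medskip
\noindent{\em The matrix.} Put $C_q=C_B\otimes^{\mathbb L}_B\Lambda$.
Localization at $q$ gives a distinguished triangle
\begin{equation}\label{triangle}
C\to C_q\to R\Gamma(\F_q,\T(-1))[-1].
\end{equation}
Using $\qf$, the third term is $[\Lambda\xrightarrow{E_q}\Lambda]$ in degrees
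$1$ and $2$. Hence $C_q$ is represented, compatibly with (\ref{triangle}), by a
matrix
\[
A_0=\begin{pmatrix}A&\alpha\\0&E_q\end{pmatrix}
\]
with a column $\alpha\in\Lambda^n$. On each local factor, this complex is the
sum of a minimal complex and a contractible one, and a minimal complex for
$C_B$ reduces to a minimal complex for $C_q$. Therefore the representative
lifts to $B$. So $C_B$ is represented by
\[
A_0+\epsilon\begin{pmatrix}A'&\alpha'\\ \beta&\gamma\end{pmatrix},
\]
where the second matrix has entries in $\Lambda/p^m$. The determinant is
\[
E_q\theta+\epsilon\big(E_q\operatorname{tr}(\adj(A)A')+\gamma\theta
-\beta\adj(A)\alpha\big).
\]
It differs from $E_q\theta+\epsilon D_\qf$ by a unit $u_0+\epsilon u_1$ of $B$.
As $E_q\theta$ is not a zero divisor, $u_0=1$. Consequently
\begin{equation}\label{cofactor}
D_\qf\equiv-\beta z\bmod(I_j,\theta),\qquad\text{where }z=\adj(A)\alpha .
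\end{equation}

\noindent{\em The column $\alpha$.} We have $Az=\theta\alpha$. So $z$ defines a
class in $H^1(C\otimes^{\mathbb L}\Lambda/\theta)$ whose boundary in $H^2(C)$
is the class of $\alpha$. Let $y$ be the image of $z$ in
$H^1(\Oh_S,\T/\theta)$. Modulo $I_j$, the class of $\alpha$ is the image of
$1\in H^0(\F_q,\T/I_j(-1))$ under the connecting map of (\ref{triangle}). After
projection to $H^2(\Oh_S,\T/I_j)$ this is the Gysin map. Under Shapiro's lemma,
$1$ is the minus part of the prime of $F_j$ below $\qf$. Hence
$\partial y\equiv\pm[\qf]$.

\medskip
\noindent{\em The row $\beta$.} Let $N=\Lambda/(I_j,\theta)$. The sequence of
$B$-modules
\[
0\to\epsilon N\to N\otimes_\Lambda B\to N\to0
\]
gives a Bockstein map
$H^1(C_q\otimes^{\mathbb L}N)\to H^2(C_q\otimes^{\mathbb L}N)$. We follow it by
the map to $H^1(\F_q,\T(-1)\otimes N)=N$ from (\ref{triangle}). In terms of the
matrix, the composition sends $(z,0)$ to $\beta z$. In terms of Galois
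cohomology, the Bockstein map is the cup product with $-\nu$, and the second
map is the residue at $q$. Now $y$ is unramified at $q$, and $\nu$ has residue
$1$ by the definition of a logarithm. So the residue of $\nu\cup y$ is
$\pm y(\phi_\qf)$. Thus $\beta z=\pm y(\phi_\qf)$ in $N$.

Together with (\ref{cofactor}) this proves the proposition, after replacing $y$
by $\pm y$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of theorem \ref{reclaw}]
Define $\delta$ by (\ref{formula}), with the sign from \ref{oneprime}. It is
continuous. Let $\qf_i$ tend to $\sigma$, and assume first that $S'=S$.

There are integers $j_i\to\infty$ such that $q_i$ splits completely in
$F_{j_i}$ for large $i$. Let $y_i$ be the class given by \ref{oneprime}. The
module $H^1(\Oh_S,\T/\theta)$ is finitely generated over $\Lambda$, hence
compact. It is therefore enough to determine the limit of $D_{\qf_i}$ along
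subsequences on which $y_i$ converges to some $y$.

Fix $j\geq m$. For large $i$, the elements $\phi_{\qf_i}$ and $\sigma$ have the
same image in the finite quotient $\Pic(\Oh_{F_j,S})/p^m$ of $\Gal(k_S/F_j)$.
Hence
\[
\partial y\equiv\partial y_i\equiv[\qf_i]\equiv a(\sigma)\bmod I_j .
\]
For large $i$, the classes $y_i$ and $y$ also agree in the finite group
$H^1(\Oh_S,\T/(I_j,\theta))$, and $y$ restricts to a continuous homomorphism on
$\Gal(k_S/F_j)$. Hence
\[
D_{\qf_i}\equiv\pm y(\phi_{\qf_i})\equiv\pm y(\sigma)\bmod(I_j,\theta).
\]
Let $j$ go to infinity. The first congruence gives
$\partial y\equiv a(\sigma)\bmod p^m$. The second gives
\[
\lim_iD_{\qf_i}=\pm\langle\partial y,\sigma\rangle
=\pm\langle a(\sigma),\sigma\rangle=\delta(\sigma)\quad\text{in }
\Lambda/(p^m,\theta).
\]

For general $S'$ we apply this with $S'$ in place of $S$. Then $\theta$ is
replaced by $E'\theta$ and $a(\sigma)$ by its restriction to $\Oh_{S'}$. If
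$\partial y=a(\sigma)$, then the image of $y$ under
$E':\T/\theta\to\T/E'\theta$ has this restriction as its boundary. So the limit
is $E'\delta(\sigma)$.

Finally, by \ref{admissible} and Chebotarev's theorem the limits determine
$\delta(\sigma)$ modulo $p^m$ for every $m$. This proves uniqueness.
\end{proof}

\section{Proof of the refined Main Conjecture}

\begin{proof}[Proof of theorem \ref{refinedmc}]
By (\ref{formula}) the function $\delta$ factors through
$\Xf=\Xf^-\oplus\Xf^+$. Since $a$ kills $\Xf^+$ and the pairing kills $\Xf^-$,
we have $\delta(\sigma)=\pm\langle a(\sigma^-),\sigma^+\rangle$. Hence
\[
\delta(\sigma\tau)-\delta(\sigma)-\delta(\tau)=
\pm\big(\langle a(\sigma^-),\tau^+\rangle+\langle a(\tau^-),\sigma^+\rangle\big),
\]
which is additive in $\sigma$ and in $\tau$. We can vary $\sigma^-$ and
$\sigma^+$ independently. By \ref{pairing} c), the expression therefore
vanishes for all $\sigma$ if and only if
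\begin{equation}\label{periods}
a(\tau^-)=0\quad\text{and}\quad\langle X^-,\tau^+\rangle=0 .
\end{equation}
If (\ref{periods}) holds, then $\delta(\tau)=0$ and $\tau$ is a period.
Conversely a period satisfies $\delta(\tau)=\delta(1)=0$, and hence
(\ref{periods}). So the periods are described by (\ref{periods}), which defines
a closed $\Gh$-submodule of $\Xf$. This proves a).

The first condition in (\ref{periods}) gives $\Gal(\Omega/K)^-=X^-$. By
\ref{pairing} d), the second implies that $\tau^+$ is trivial in $X^+$. So
every period is trivial on $L$, which proves b).

The first assertion of c) is \ref{descent} b). For the second put
$M=T^\vee(1-r)$. By Artin-Verdier duality, $H^2(\Oh_S,T(r))^\vee$ is the first
cohomology of $\Gal(k_S/k)$ with coefficients in $M$, relative to the local
Galois groups at $S$. The archimedean places do not contribute because $p$ is
odd. This group is an extension of
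\[
\ker\Big(H^1(\Oh_S,M)\to\bigoplus_{v\in S}H^1(k_v,M)\Big)
\]
by the cokernel of the corresponding map on $H^0$. The relative cohomology of
$\Gal(\Omega/k)$ has the same description, with the same groups $H^0$. A class
in the kernel restricts to a homomorphism on $G_K$ which factors through $X$.
As $L\subset\Omega$, it is inflated from $\Gal(\Omega/k)$. Inflation is
injective on $H^1$, globally and locally. So the two kernels agree, and the
five lemma gives c).
\end{proof}

\section{Proof of the refined Bloch-Kato formula}

Let $r\geq2$. By (\ref{formula}) and \ref{pairing} a) we have
\[
\lambda_r(\sigma)=\pm h_{a_r(\sigma^-)}(\sigma^+).
\]

\subsection{The formula for $\Sha(F,r)$}

\begin{lemma}\label{gauss}
Let $Y\subset\Xf^-$ be a closed subgroup and $Z=a_r(Y)$. Then for
$t\in\Z_p[G]$
\[
\int_{Y\oplus\Xf^+}\psi(t\lambda_r(\sigma))\,d\sigma=\frac1{\#\,tZ}.
\]
\end{lemma}

\begin{proof}
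Fix $\sigma^-\in Y$, put $x=a_r(\sigma^-)$, and integrate the character
$\sigma^+\mapsto\psi(\pm h_{tx}(\sigma^+))$ over $\Xf^+$. By equivariance,
$h_{tx}(\Xf^+)$ is a $\Z_p[G]$-submodule of $\Q_p[G]/\Z_p[G]$. The character
$\psi$ is non-trivial on every non-zero submodule. By \ref{pairing} b), the
inner integral is therefore $1$ if $tx=0$ and $0$ otherwise. As $x$ is
uniformly distributed in the finite group $Z$, the total integral is
$\#\ker(t|_Z)/\#Z=1/\#\,tZ$.
\end{proof}

For $Y=\Xf^-$ we have $Z=\Sha(F,r)^\eta$. This proves (\ref{bk1}).

\subsection{The formula for $\Sha(F,1-r)$}

The classes in $U=H^1(\Oh_{F,S},\Z_p(1-r))^\eta$ restrict to homomorphisms
$\Xf\to\Z_p$. These vanish on $\Xf^+$, since $\eta=-(-1)^{1-r}$. So the image
of $G_K^{(r)}$ in $\Xf$ is $Y\oplus\Xf^+$, where $Y\subset\Xf^-$ is their
common kernel. By \ref{gauss}, formula (\ref{bk2}) follows from the next lemma.

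\begin{lemma}
The $\Z_p[G]$-module $a_r(Y)$ is Pontryagin dual to $\Sha(F,1-r)^\eta$.
\end{lemma}

\begin{proof}
Let $W$ be the image of $U\otimes\Q_p/\Z_p$ in
$H^1(\Oh_{F,S},\Q_p/\Z_p(1-r))^\eta$. It is the kernel of the connecting map to
$H^2(\Oh_{F,S},\Z_p(1-r))^\eta$.

Generators $u_1,\dots,u_s$ of $U$ embed $\Xf^-/Y$ as a closed subgroup of
$\Z_p^s$. So every character of $\Xf^-/Y$ has the form $\sum u_i\otimes x_i$
with $x_i\in\Q_p/\Z_p$. By \ref{descent} a), a class in $\Sha^1(F,1-r)^\eta$
thus vanishes on $Y$ if and only if it lies in $W$. Hence Poitou-Tate duality
and the connecting map give
\[
a_r(Y)^\vee=\Sha^1(F,1-r)^\eta\big/\big(W\cap\Sha^1(F,1-r)^\eta\big)
\hookrightarrow\Sha(F,1-r)^\eta .
\]

It remains to show that the last map is onto. Its target is dual to
$\Sha^1(F,r)^\eta$, which is finite by (\ref{acyclic}). So every element $x$ of
the target is torsion, and is the image of some
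$h\in H^1(\Oh_{F,S},\Q_p/\Z_p(1-r))^\eta$. As $x$ is locally trivial, the
localizations of $h$ lift to an element of
$\big(\bigoplus_{v\mid S}H^1(F_v,\Q_p(1-r))\big)^\eta$. The localization map
from $H^1(\Oh_{F,S},\Q_p(1-r))^\eta$ to this space is onto, because its
cokernel embeds into the dual of $H^1(\Oh_{F,S},\Q_p(r))^\eta=0$. We can
therefore change $h$ by an element of $W$ and make it locally trivial.
\end{proof}

For the last assertion of theorem \ref{refinedbk}, let $n'\equiv
n\bmod(p-1)p^N$ with $n,n'\neq1$. By \ref{descent} b) there is an isomorphism
of $\Z_p[G]$-modules
\[
\Sha(F,n')^\pm/p^{N+1}\cong\Sha(F,n)^\pm/p^{N+1}.
\]
If $p^N$ kills $\Sha(F,n)^\pm$, then by Nakayama's lemma it kills
$\Sha(F,n')^\pm$ as well, and the two modules are isomorphic. Taking $n'=r$ or
$n'=1-r$ completes the proof of \ref{refinedbk}.

\subsection{End of proof: Dirichlet $L$-values}

\begin{proof}[Proof of corollary \ref{dirichlet}]
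Let $S$ be the set of primes dividing $f$. Choose $e$ with
$p^e\in\theta_rR$. For $q\equiv1\bmod p^e$ use the logarithm $\log_\qf$ modulo
$p^e$ to define
\[
\lambda(\qf)=\pi_r(D_\qf)/\theta_r\in\theta_r^{-1}R/R .
\]
The function $\lambda_r$ on $\Gal(\Q_S/K)$ is continuous with values in the
same finite set. Extend it to a locally constant function $\tilde\lambda$ on
$\Gal(\Q_S/\Q)$.

For large $m$ we have $\lambda(\qf)=\tilde\lambda(\phi_\qf)$ whenever
$q\notin S\cup\{l\}$ splits completely in $F_m$. Otherwise compactness would
give a sequence of counterexamples tending to some $\sigma\in G_K$, against
theorem \ref{reclaw}. For large $m$, moreover, $\tilde\lambda$ has the same
distribution on $\Gal(\Q_S/F_m)$ as on $\Gal(\Q_S/K)$, because it factors
through a finite quotient in which these two groups have the same image.

Conjugating $\qf$ by $g\in G_\Q$ conjugates $\phi_\qf$ and multiplies
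$\log_\qf$ by $\kappa(g)$. So averaging over $\log$ amounts to averaging over
the conjugacy class of $\phi_\qf$. By Chebotarev's theorem, the average of
$\psi(t\lambda(\qf))$ is the integral in (\ref{bk1}).

It remains to compute $\lambda(\qf)$. The partial zeta function of the class of
$a$ modulo $fq$ has the value $-(fq)^{r-1}B_r(a/fq)/r$ at $1-r$. These values
have $p$-adic denominators bounded by some $p^d$ which is independent of $q$.
We also have $\pi_r(E_q)=1-q^{r-1}\equiv0\bmod p^m$. So the coefficient of
$\epsilon$ in definition \ref{derivative}, computed with $\log_\qf$ modulo
$p^m$, gives
\[
\pi_r(D_\qf)\equiv(1-l^r\sigma_l^{-1})\frac{(fq)^{r-1}}{r}\,b_{q,\log_\qf}
\bmod p^{m-d},
\]
while $\theta_r=-(1-l^r\sigma_l^{-1})f^{r-1}b/r$. For large $m$ it follows that
$\lambda(\qf)=-b_{q,\log_\qf}/b$ in $R_\Q/R$. Replacing $t$ by $-t$ proves the
corollary.
\end{proof}

\rem Let $F=\Q$ and let $r$ be even. Then $H^2(\Q_p,\Z_p(r))=0$, so that
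$\Sha(\Q,r)=H^2(\Z[1/p],\Z_p(r))$. This group is $K_{2r-2}(\Z)\otimes\Z_p$ by
the theorem of Rost and Voevodsky. By the distribution relation, passing from
$f=1$ to $f=p$ multiplies $b$ and $b_{q,\log}$ by the same factor
$p^{1-r}(1-p^{r-1})$, up to an error which tends to zero as $m$ grows. This
gives the formula of the introduction.

\end{document}
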